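\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{bigthm}{Theorem}
\newtheorem{bigcor}[bigthm]{Corollary}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Observation}
\newtheorem{example}[thm]{Example}
\newtheorem{reminder}[thm]{Reminder}
\newtheorem{setup}[thm]{Setup and Notation}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\sO}{\mathscr O}
\newcommand{\sL}{\mathscr L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
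\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\dlog}{dlog}

\title[Singularities of klt varieties with trivial canonical class]
{Singularities of klt varieties with trivial canonical class:
Wronskians, local volumes, and local fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J32, 14B05, 14E30, 14C20}

\begin{document}

\begin{abstract}
We bound the singularities of projective klt varieties with numerically trivial
canonical class without bounding the degree of a polarisation. The normalised
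volume of a point is bounded below in terms of the dimension and one
scale-invariant number, which measures how small a subvariety through the point
can be if it is not of general type. Bounds for the local fundamental group, the
multiplicity and the embedding dimension follow. We also prove an explicit
inequality of Miyaoka type for the singular locus, in every dimension. The main
tool is a Wronskian divisor whose vanishing at a singular point is governed by
the normalised volume.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The work of Greb, Guenancia and Kebekus on the holonomy of singular Ricci-flat
metrics is one of the steps that led to the following structure theorem. The
assertion about fundamental groups is a recent addition.

\begin{thm}[Decomposition Theorem, \cite{Dru18,GGK19,HP19,FGSW26}]\label{thm:dec}
Every projective klt variety with numerically trivial canonical class has a
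quasi-\'etale cover that is a product of an Abelian variety with Calabi-Yau and
irreducible holomorphic symplectic varieties whose smooth loci are simply
connected. \qed
\end{thm}

This theorem says nothing about the singularities of the factors. One expects
the factors to fall into finitely many deformation types in each dimension. If
so, their singularities are bounded in terms of the dimension alone, just as a
singular $K3$ surface has no point of type $A_k$ with $k\geq 20$.

There are two established ways to bound singularities. If $X$ carries an ample
\emph{integral} divisor of bounded volume, then $X$ belongs to a bounded family
by Birkar's theorem, \cite{Bir23}. If $X$ carries a Ricci-flat metric of volume
one and bounded \emph{diameter}, then the Bishop-Gromov inequality, available by
\cite{GSS26}, bounds the volume densities from below. But the degrees of
polarisations are unbounded already for $K3$ surfaces, and Ricci-flat metrics
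can collapse even within one polarised family. In this paper we obtain bounds
that need neither assumption.

\subsection{Local volumes}

We measure a klt singularity $x\in X$ by Li's normalised volume $\hvol(x,X)$,
\cite{Li18}. It equals $n^n/|G|$ for a quotient $\bC^n/G$ by a finite group
acting freely in codimension one. Given an ample $\bQ$-divisor $H$ on an
$n$-dimensional variety $X$ with $K_X\equiv 0$, set
\[
\theta(x,H):=\inf_Z\ \frac{(H^{\dim Z}\cdot Z)^{1/\dim Z}}{(H^n)^{1/n}},
\]
where $Z$ runs over the positive-dimensional subvarieties through $x$ that are
not of general type. Since $Z=X$ is allowed, $0<\theta(x,H)\leq 1$. This number
does not change when $H$ is rescaled. A lower bound for it does not bound the
degree of $X$, see Example~\ref{ex:kummer}.

\begin{bigthm}[Boundedness of local volumes, Theorem~\ref{thm:main}]\label{thm:A}
For every $n\geq 2$ and $\theta>0$ there is a number $\delta=\delta(n,\theta)>0$
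with the following property. Let $X$ be an $n$-dimensional projective klt
variety with $K_X\equiv 0$, let $H$ be an ample $\bQ$-divisor, and let $x\in X$
be a point with $\theta(x,H)\geq\theta$. Then
\[
\hvol(x,X)\geq\delta
\qquad\text{and}\qquad
\lct_x(X;D)\geq\delta\cdot(H^n)^{-1/n}
\]
for every effective $\bQ$-Cartier $\bQ$-divisor $D\equiv H$.
\end{bigthm}

The singularity need not be isolated, and nothing is assumed about its index.
Theorem~\ref{thm:main} is more general: it only requires $H-K_X$ to be nef.

\subsection{Local fundamental groups}

Write $\pi_1^{\mathrm{loc}}(x)$ for the fundamental group of the smooth locus of
a small conical neighbourhood of $x$. Combined with the local theory of Xu and
Zhuang, Theorem~\ref{thm:A} has the following consequence.

\begin{bigcor}[Boundedness of singularities, Section~\ref{ssec:AB}]\label{cor:B}
In the situation of Theorem~\ref{thm:A}, the order of
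$\pi_1^{\mathrm{loc}}(x)$, the multiplicity and the embedding dimension of $X$
at $x$ are bounded in terms of $n$ and $\theta$. So are the orders of the
stabilisers over $x$ in any quasi-\'etale Galois cover of $X$.

In particular, all these numbers are bounded in terms of $n$ alone, unless $x$
lies on a subvariety $Z$ with $0<\dim Z<n$ that is not of general type.
\end{bigcor}

\subsection{The number of singular points}

Miyaoka bounded the number of quotient singularities on a surface using the
second Chern class, \cite{Miy84}. The second Chern class does not see
singularities of higher codimension. The next inequality sees all of them.

\begin{bigthm}[Counting singularities, Section~\ref{sec:count}]\label{thm:C}
Let $X$ be a projective klt variety of dimension $n\geq 2$ with $K_X\equiv 0$,
let $H$ be an ample $\bQ$-divisor, and let $\varepsilon$ be the infimum of the
Seshadri constants of $H$ at the smooth points of $X$. Let $Z_j$ be the
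irreducible components of the singular locus, with generic points $\eta_j$ and
codimensions $p_j$. Then
\begin{equation}\label{eq:C}
\sum_j\Bigl(p_j-\hvol(\eta_j,X)^{1/p_j}\Bigr)_+^{p_j}
\Bigl(\frac{\varepsilon}{n+1}\Bigr)^{p_j}\,H^{n-p_j}\cdot Z_j\ \leq\ H^n .
\end{equation}
In particular, summing over the isolated singular points,
\begin{equation}\label{eq:C2}
\sum_x\Bigl(1-|\pi_1^{\mathrm{loc}}(x)|^{-1/n}\Bigr)^n\ \leq\
\Bigl(1+\frac1n\Bigr)^n\frac{H^n}{\varepsilon^n}.
\end{equation}
If $(H^{\dim Z}\cdot Z)^{1/\dim Z}\geq\theta\,(H^n)^{1/n}$ for all
positive-dimensional subvarieties $Z$, then the number of isolated singular
points is bounded in terms of $n$ and $\theta$.
\end{bigthm}

\subsection{Wronskian divisors}

Both theorems rest on the following construction. We write $A(v)$ for the log
discrepancy of a valuation and $\varepsilon(L,y)$ for a Seshadri constant.

\begin{bigthm}[Wronskian divisors, Section~\ref{sec:wronski}]\label{thm:D}
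Let $X$ be an $n$-dimensional projective klt variety, $L$ an ample $\bQ$-divisor
and $y$ a smooth point with $\varepsilon(L,y)>n+1$. Let $\Sigma$ be a finite set
of divisorial valuations and let $\epsilon>0$. Then there is an effective
$\bQ$-divisor $W\sim_\bQ K_X+L$ with $y\notin\supp W$ such that
\[
v(W)\ \geq\ p\cdot\vol(v)^{-1/p}-A(v)-\epsilon
\]
for every $v\in\Sigma$, where $p$ is the codimension of the centre of $v$.
\end{bigthm}

Each valuation separately can be treated by counting sections. The point of
Theorem~\ref{thm:D} is that a single divisor serves all of them, and that its
class does not grow with $\Sigma$.

Theorem~\ref{thm:A} is deduced as follows. We show that a point of very small
normalised volume carries many valuations of small normalised volume that impose
nearly independent conditions. The Wronskian divisor satisfies all of these
conditions at once, so its non-klt locus has very large multiplicity. On the
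other hand, the Minimal Model Program bounds this multiplicity by an
intersection number.

\subsection{What is not proved}

The result one would like is Theorem~\ref{thm:A} with $\delta$ independent of
$\theta$, and we do not prove it. What we show is that a counterexample must
have a specific shape: the bad points must lie on subvarieties that are not of
general type and whose normalised degrees tend to zero, for every choice of
polarisations. Excluding this needs a further idea, because in the generality of
Theorem~\ref{thm:main} the assumption on subvarieties is necessary, see
Example~\ref{ex:markov}.

\subsection{Earlier work}

Xu recently bounded the Hodge numbers of strict Calabi-Yau threefolds and
obtained cohomological bounds in higher dimensions, \cite{Xu26}. Determinants of
jet evaluations appear in that work as well. The threshold estimate in
Theorem~\ref{thm:A} is an analogue, for rational polarisations with unbounded
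denominators, of Birkar's theorem on singularities of linear systems,
\cite{Bir21}. Our proof uses his theorem on complements, \cite{Bir19}.

Wronskians of high weight at singular points of Gorenstein curves were studied
by Widland and Lax, \cite{WL90}. Estimating a Wronskian in a basis adapted to a
filtration goes back to Cartan and underlies the work of Ru and Vojta,
\cite{RV20}. The count of sections is the one behind the Fujita-Liu inequality,
\cite{Liu18}, and the auxiliary weights used to pass from a generic point to a
closed point also appear in \cite{Kim26}. Section~\ref{sec:nklt} is an algebraic
substitute for Demailly's self-intersection inequality, \cite{Dem92}. It uses
the Minimal Model Program in the manner of \cite{BBP13}.
Proposition~\ref{prop:sesh} is a variant of the estimates of \cite{AS95,EKL95}.

\subsection{Outline of the paper}

\subsubsection*{Part~\ref*{part:I}}
We fix notation, state the results taken from the literature, and introduce the
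setting of the main theorem.

\subsubsection*{Part~\ref*{part:II}}
We construct Wronskian divisors and the valuations to which they will be
applied. The two sections of this part are independent of each other.

\subsubsection*{Part~\ref*{part:III}}
We bound multiplicities of non-klt loci, prove Theorems~\ref{thm:A}
and~\ref{thm:C}, and discuss two examples.

\part{Preparations}\label{part:I}

\section{Notation and conventions}

\subsection{Global conventions}

We work over $\bC$ and use the terminology of \cite{KM98}. Subvarieties are
closed and irreducible. A variety is of general type if a resolution is. The
letters $x,y$ denote closed points, while $\eta$ may be any scheme-theoretic
point. We call $\eta$ a \emph{generisation} of $x$ if $x$ lies in its closure.
The non-klt locus of a pair is $\Nklt(X,D)$. The multiplicity of an
$\fm$-primary ideal $\fa$ in a local ring is $e(\fa)$. If an ideal sheaf $\fa$
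becomes invertible on a birational model, $\ddiv(\fa)$ is the effective divisor
that it defines there. Finally, $a_+=\max\{a,0\}$.

\subsection{Valuations and local volumes}

Let $X$ be klt, let $\eta\in X$ have codimension $p\geq1$, and let
$R=\sO_{X,\eta}$. For a divisorial valuation $v$ centred at $\eta$, put
$\fa_\beta(v)=\{f\in R\mid v(f)\geq\beta\}$ and
\[
\vol(v)=\lim_{\beta\to\infty}\frac{\len R/\fa_\beta(v)}{\beta^p/p!}
=\lim_{\beta\to\infty}\frac{e(\fa_\beta(v))}{\beta^p}.
\]
The limits exist and agree, \cite{Cut13}, and they are positive by Izumi's
inequality. We set
\[
\hvol(\eta,X)=\inf_v A(v)^p\vol(v),
\]
with $v$ running over these valuations. For closed points this is Li's
invariant, see \cite{LLX20}.

\begin{reminder}\label{rem:val}
If $\fa\subset R$ is $\fm$-primary, then $\fa^k\subseteq\fa_{k\,v(\fa)}(v)$ for
all $k$. Hence
\begin{equation}\label{eq:val}
v(\fa)^p\vol(v)\leq e(\fa).
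\end{equation}
If $R$ is regular, then $v(f)\leq A(v)\ord_\fm(f)$ for all $f\in R$. Hence
$\hvol(\eta,X)\geq1$.
\end{reminder}

\subsection{Multiplicities and intersection numbers}

We need the following standard form of B\'ezout's inequality.

\begin{lem}[B\'ezout inequality]\label{lem:bezout}
Let $g\colon\widetilde X\to X$ be a resolution of an $n$-dimensional normal
projective variety. Let $L$ be a nef $\bQ$-divisor on $X$ and $N$ an effective
$\bQ$-divisor on $\widetilde X$ such that $M=g^*L-N$ is nef. Let $Z_j$ be
distinct irreducible components of $g(\supp N)$, of codimension $p_j$. Assume
that $N=\gamma\ddiv(\fa_j)$ over the local ring at the generic point of $Z_j$,
for an $\fm$-primary ideal $\fa_j$. Then
\[
\sum_j\gamma^{p_j}e(\fa_j)\,L^{n-p_j}\cdot Z_j\ \leq\ L^n-M^n\ \leq\ L^n .
\]
\end{lem}

\begin{proof}
We have $L^n-M^n=\sum_{p=1}^nN\cdot M^{p-1}\cdot g^*L^{n-p}$, and every
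component of $N$ contributes non-negatively to every term. Let $N_j$ be the part
of $N$ whose components map onto $Z_j$. The class $g_*(N_j\cdot M^{p_j-1})$ is a
multiple of $Z_j$. Its coefficient is computed over the generic point of $Z_j$,
where it equals $N\cdot(-N)^{p_j-1}=\gamma^{p_j}e(\fa_j)$, see
\cite[Sect.~4.3]{Ful98}.
\end{proof}

\subsection{Results from the literature}

Besides the Minimal Model Program of \cite{BCHM10}, we use the following.

\begin{fact}[{Complements, \cite[Thm.~1.8]{Bir19}}]\label{fact:compl}
For each $n$ there is a positive integer $I_n$ with the following property. Let
$Y\to X$ be a projective birational morphism of normal $n$-folds, with $Y$ of
Fano type over $X$. Let $E$ be a reduced divisor such that $(Y,E)$ is log
canonical and $-(K_Y+E)$ is nef over $X$. Then, over a neighbourhood of any
point of $X$, there is $B^+\geq E$ such that $(Y,B^+)$ is log canonical and
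$I_n(K_Y+B^+)\sim0$.
\end{fact}

\begin{fact}[{Length of extremal rays, \cite[Thm.~1]{Kaw91}}]\label{fact:length}
Let $(Y,B)$ be a projective klt pair of dimension $n$, and consider the
contraction of a $(K_Y+B)$-negative extremal ray. Every point of a
positive-dimensional fibre lies on a contracted rational curve $C$ with
$-(K_Y+B)\cdot C\leq2n$.
\end{fact}

Kawamata's theorem gives covering families of such curves, and components of
their limits pass through the remaining points.

\begin{fact}[{Adjunction, \cite[Thm.~1.2]{FH23}}]\label{fact:adj}
Let $Z$ be a log canonical centre of a projective pair $(X,D)$, with $D\geq0$,
that is log canonical at the generic point of $Z$. On a suitable resolution $Z'$
of the normalisation $Z^\nu$, the pull-back of $K_X+D$ is $\bQ$-linearly
equivalent to $K_{Z'}+B+M$, where $M$ is nef and the negative part of $B$ is
exceptional over $Z^\nu$.
\end{fact}

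\begin{fact}[Plurigenera]\label{fact:pluri}
\leavevmode
\begin{enumerate}
\item\label{il:HM} The canonical volumes of $d$-dimensional varieties of general
type have a positive lower bound depending only on $d$, \cite{HM06,Tak06}.
\item\label{il:Tak} Plurigenera are constant in smooth projective families, by a
theorem of Siu. If a variety is projective over a smooth curve, with irreducible
general fibre, then the plurigenera of each component of a special fibre are at
most those of the general fibre. See \cite{Tak07} for both statements.
\end{enumerate}
\end{fact}

\begin{fact}[{Successive minima, \cite[Thm.~0.3]{AI20}}]\label{fact:AI}
Let $H$ be an ample $\bQ$-divisor on an $n$-dimensional projective variety, and
let $y$ be a very general point. If $\ord_yD\leq w$ for all effective
$D\sim_\bQ H$, then $H^n\leq n!\,w^{n-1}\varepsilon(H,y)$.
\end{fact}

\begin{fact}[Local volumes control singularities]\label{fact:local}
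Let $x\in X$ be an $n$-dimensional klt singularity.
\begin{enumerate}
\item\label{il:pi} The group $\pi_1^{\mathrm{loc}}(x)$ is finite, of order at
most $n^n/\hvol(x,X)$, by \cite{Bra21} and \cite[Cor.~1.4]{XZ21}.
\item\label{il:mult} Multiplicity and embedding dimension are bounded in terms
of $n$ and a lower bound for $\hvol(x,X)$, \cite[Thm.~1.3]{XZ24}.
\item\label{il:gap} If $x$ is singular, then $n^n-\hvol(x,X)$ has a positive
lower bound depending only on $n$, by \cite[Thm.~1.6]{LX19} and
\cite[Thm.~1.2]{XZ24}.
\end{enumerate}
\end{fact}

\section{The standard setting}

\begin{setup}[Standard setting]\label{set}
Let $X$ be a projective klt variety of dimension $n\geq2$. Let $H$ be an ample
$\bQ$-divisor such that $H-K_X$ is nef, and let $V\geq H^n$ be a real number. A
positive-dimensional subvariety $Z\subseteq X$ is \emph{thin} if it is not of
general type and $H^{\dim Z}\cdot Z<1$. A closed point is \emph{thick} if it
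lies on no thin subvariety. We assume that a thick point $x\in X$ is given.
\end{setup}

\begin{lem}[Very general points are thick]\label{lem:general}
In Setting~\ref{set}, a very general point of $X$ is thick.
\end{lem}

\begin{proof}
The subvarieties of degree less than one are parametrised by finitely many
irreducible families. After stratifying, each family has a simultaneous
resolution. By Fact~\ref{fact:pluri}\ref{il:Tak}, either all of its members are
thin or none is. It suffices to show that no family of thin subvarieties
dominates $X$.

Suppose that one does. Its closure in the Chow variety then contains a cycle
passing through $x$. This cycle is the limit of a one-parameter family of thin
subvarieties. A component through $x$ has degree less than one, and it is not of
general type by Fact~\ref{fact:pluri}\ref{il:Tak}. This contradicts the
thickness of $x$.
\end{proof}

\begin{lem}[Degrees of non-klt centres]\label{lem:degree}
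There is a number $\vartheta_n\in(0,1]$, depending only on $n$, such that the
following holds in Setting~\ref{set}. We have $H^n\geq\vartheta_n$. If $D$ is an
effective $\bQ$-Cartier $\bQ$-divisor with $H-D$ nef, and if $Z\ni x$ is an
irreducible component of $\Nklt(X,D)$, then $H^{\dim Z}\cdot Z\geq\vartheta_n$.
\end{lem}

\begin{proof}
Points have degree one, and so does every subvariety through $x$ that is not of
general type have degree at least one. Only varieties of general type remain. If
$X$ is of general type, its canonical volume is at most $\vol(K_X)\leq H^n$.

Let $Z$ be of general type and of dimension $d>0$. Let $c\leq1$ be the log
canonical threshold of $D$ at the generic point of $Z$. Since $Z$ is a component
of the non-klt locus, it is a log canonical centre of $(X,cD)$. The divisor
$2H-K_X-cD$ is nef, so Fact~\ref{fact:adj} gives
\[
\vol(K_{Z'})\leq\vol\bigl((K_X+cD)|_{Z^\nu}\bigr)\leq2^d\,H^d\cdot Z .
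\]
In both cases we conclude by Fact~\ref{fact:pluri}\ref{il:HM}.
\end{proof}

\part{Wronskians and valuations}\label{part:II}

\section{Proof of Theorem~\ref*{thm:D} (``Wronskian divisors'')}\label{sec:wronski}

\subsection*{Step 1. Construction of the divisor}

Let $k$ be large and divisible, so that $kL$ and $kK_X$ are Cartier. Put
\[
\sL=\sO_X(kL),\qquad m=(n+1)k,\qquad r=\binom{m+n}{n}.
\]
Since $\varepsilon(L,y)>n+1$, the sections of $\sL$ generate $m$-jets at $y$,
\cite[Thm.~5.1.17]{Laz04}. Choose a subspace $U\subseteq H^0(X,\sL)$ of
dimension $r$ that maps isomorphically onto the $m$-jets at $y$.

Over $X_{\reg}$, the jet bundle $J^m\sL$ has a filtration with quotients
$\operatorname{Sym}^j\Omega^1_X\otimes\sL$ for $0\leq j\leq m$. Summing over
multi-indices $I\in\bN^n$, we have
\begin{equation}\label{eq:sumI}
\sum_{|I|\leq m}I_1=\frac{rm}{n+1}=rk .
\end{equation}
It follows that $\det J^m\sL=\sL^{\otimes r}\otimes\omega_X^{\otimes rk}$. The
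determinant of $U\otimes\sO_X\to J^m\sL$ extends by normality to a section $w$
of $\sO_X(rk(K_X+L))$, and $w(y)\neq0$. Set $W=\frac1{rk}\ddiv(w)$.

Let $z_1,\dots,z_n$ be a transcendence basis of $\bC(X)$, let $s$ be a rational
section of $\sL$, and let $f_1s,\dots,f_rs$ be any basis of $U$. Up to a
non-zero constant, $w$ equals
$\det(\partial^If_i)\,s^r\otimes(dz_1\wedge\dots\wedge dz_n)^{rk}$. By
\eqref{eq:sumI}, this is
\begin{equation}\label{eq:w}
\det\bigl(z^I\partial^If_i\bigr)_{|I|\leq m,\ i\leq r}\cdot
s^r\otimes(\dlog z_1\wedge\dots\wedge\dlog z_n)^{rk}.
\end{equation}

Since $\Sigma$ is finite, it suffices to fix one $v\in\Sigma$ and to prove the
required inequality for all large $k$. By homogeneity we may assume that
$v=\ord_F$ for a prime divisor $F$ on a resolution $\rho\colon X'\to X$. Let
$Z=\rho(F)$, let $d=n-p$ be its dimension and $R$ the local ring at its generic
point. Put $b=\vol(v)^{-1/p}$.

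\subsection*{Step 2. An auxiliary valuation}

Choose $t_1,\dots,t_d\in R$ that restrict to a transcendence basis of $\bC(Z)$.
Let $x'\in F$ be a very general point, chosen after $W$, and put $x_0=\rho(x')$.
By generic smoothness, there are regular parameters $z_1,\dots,z_n$ at $x'$ such
that $F=\{z_1=0\}$ and $z_{p+j}=t_j-t_j(x_0)$ for $1\leq j\leq d$. Let $u$ be
the monomial valuation on $\bC[[z_1,\dots,z_n]]$ with
\[
u(z_1)=1,\qquad u(z_2)=\dots=u(z_p)=0,\qquad u(z_{p+1})=\dots=u(z_n)=b .
\]
On $\sO_{X,x_0}$ we have $u\geq v$.

Take $s$ to be a generator of $\sL$ at $x_0$, so that $f_i\in\sO_{X,x_0}$. A
generator of $\sO_X(kK_X)$ at $x_0$ pulls back, near $x'$, to a unit times
\[
\bigl(z_1^{A(v)}z_2\cdots z_n\bigr)^k(\dlog z_1\wedge\dots\wedge\dlog z_n)^k .
\]
A local equation of $rkW$ pulls back to a unit times a power of $z_1$, so $u$
and $v$ agree on it. The operators $z^I\partial^I$ multiply every monomial by a
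constant, and hence do not decrease $u$. Formula~\eqref{eq:w} therefore gives
\begin{equation}\label{eq:vW}
v(W)\ \geq\ \frac1{rk}\sum_{i=1}^ru(f_i)-A(v)-db
\end{equation}
for every basis of $U$.

\subsection*{Step 3. Counting sections}

For $j\in\bN$ let $\mathscr I_j\subseteq\sO_X$ be the ideal sheaf of functions
with $v\geq j$. The quotients $\mathscr I_j/\mathscr I_{j+1}$ are coherent
$\sO_Z$-modules. As $x_0\in Z$ is very general, they are all free at $x_0$, and
$z_{p+1},\dots,z_n$ are regular parameters of $Z$ at $x_0$. Lift a basis of each
of these modules. The space $\sO_{X,x_0}/\{u\geq\beta\}$ is then spanned by the
products of a lifted basis element of index $j$ with a monomial of degree $a$ in
$z_{p+1},\dots,z_n$, where $j+ab<\beta$. Its dimension is thus at most
\[
\Phi(\beta):=\sum_{J\in\bN^d}\len R/\fa_{\beta-b|J|}(v).
\]
The function $\Phi$ depends only on $v$, and not on $k$ or $x'$. Comparing the
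sum with an integral, we find for $\beta\to\infty$ that
\[
\Phi(\beta)=(1+o(1))\,\frac{\vol(v)\,\beta^n}{b^d\,n!}
=(1+o(1))\,\frac{(\beta/b)^n}{n!}.
\]

Choose the basis of $U$ compatible with the filtration defined by $u$. At most
$\Phi(\beta)$ of the $f_i$ then satisfy $u(f_i)<\beta$. Since
$r=(1+o(1))\,m^n/n!$, we obtain for $k\to\infty$
\[
\sum_{i=1}^ru(f_i)\ \geq\ \int_0^{bm}\bigl(r-\Phi(\beta)\bigr)\,d\beta
=(1+o(1))\,\frac{n}{n+1}\,rbm=(1+o(1))\,rk\cdot nb .
\]
Together with \eqref{eq:vW}, this yields $v(W)\geq pb-A(v)-o(1)$. \qed

\section{Points of small volume}\label{sec:chain}

A single valuation $v$ satisfies $\gamma\,v(\fa)\geq\vol(v)^{-1/p}$ for suitable
$\fa$ and $\gamma$ with $\gamma^pe(\fa)$ close to one. At a point of small
normalised volume, we now find valuations of small normalised volume for which
it is expensive to satisfy these conditions simultaneously.

\begin{prop}[Independent valuations]\label{prop:chain}
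Let $X$ be a klt variety of dimension $n$ and $\eta\in X$ a point of codimension
$p\geq2$. Let $\sigma>0$, let $J$ be a positive integer, and assume that
\[
\hvol(\eta,X)^{1/p}<\sigma_0:=\frac{\sigma}{I_n\,2^{J(p-1)}},
\]
with $I_n$ as in Fact~\ref{fact:compl}. Then there is a finite, non-empty set
$\Sigma$ of divisorial valuations centred at $\eta$ with the following
properties.
\begin{enumerate}
\item\label{il:ch1} Every $v\in\Sigma$ satisfies
$A(v)\leq\sigma\vol(v)^{-1/p}$.
\item\label{il:ch2} If $\fa\subset\sO_{X,\eta}$ is $\fm$-primary, if $\gamma>0$,
and if $\gamma\,v(\fa)\geq\vol(v)^{-1/p}$ for all $v\in\Sigma$, then
$\gamma^pe(\fa)\geq J/(2\cdot3^p)$.
\end{enumerate}
\end{prop}

The proof takes up the rest of this section. Write $R=\sO_{X,\eta}$. We shrink
$X$ around $\eta$ without further mention.

\subsection*{Step 1. A blow-up and a divisor of small order}

Choose $v_0$ centred at $\eta$ with $A(v_0)\vol(v_0)^{1/p}<\sigma_0$. The log
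canonical threshold $c$ of $\fb=\fa_\beta(v_0)$ is at most $A(v_0)/\beta$. For
large $\beta$, we thus have $c\cdot e(\fb)^{1/p}<\sigma_0$. Let $E$ be a divisor
that computes $c$. It is centred at $\eta$. Writing $\nu=\vol(\ord_E)$,
Inequality~\eqref{eq:val} gives
\begin{equation}\label{eq:E}
A(E)\,\nu^{1/p}<\sigma_0 .
\end{equation}

Let $D$ be $c$ times the average of many general members of $\fb$. Then $(X,D)$
is log canonical, and $E$ is a log canonical place. Apply
\cite[Cor.~1.4.3]{BCHM10} to the klt pair $(X,(1-\epsilon)D)$ for small
$\epsilon>0$, and pass to the ample model of $-E$ over $X$. This gives a
projective birational morphism $\pi\colon Y\to X$ whose only exceptional divisor
is $E$, such that $-E$ is $\pi$-ample and $Y$ is of Fano type over $X$. The pair
$(Y,E)$ is log canonical and
\begin{equation}\label{eq:KY}
K_Y+E=\pi^*K_X+A(E)\,E .
\end{equation}

Take $B^+$ from Fact~\ref{fact:compl} and put $\Lambda=I_n\,\pi_*B^+$. This is
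an effective \emph{integral} divisor. It is $\bQ$-Cartier because
$\Lambda\sim-I_nK_X$. As $E$ has coefficient one in $B^+$, we have
\[
\pi^*\Lambda=\Lambda_Y+\lambda E\qquad\text{with}\qquad\lambda=I_n\,A(E),
\]
where $\Lambda_Y$ is the strict transform. Let $f\in R$ be an equation of a
Cartier multiple of $\Lambda$, and put $\varphi=\ord_E(f)$.

\subsection*{Step 2. Definition of $\Sigma$}

From now on we work over $\Spec R$. Choose $m$ such that the ideal
$\fc=\fa_m(\ord_E)$ generates the invertible sheaf $\sO_Y(-mE)$. The closed
fibre of $\pi$ is supported on $E$, and $\nu=E\cdot(-E)^{p-1}$. Let
$g_1,\dots,g_{p-1}$ be general $\bC$-linear combinations of generators of $\fc$,
and write $\ddiv(\pi^*g_i)=G_i+mE$.

The closed fibre of $\Lambda_Y$ has dimension $p-2$. The intersection
$G_1\cap\dots\cap G_{p-1}$ is therefore disjoint from $\Lambda_Y$, and it meets
$E$ in finitely many points. Hence $f,g_1,\dots,g_{p-1}$ is a system of
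parameters of $R$. By the projection formula, its multiplicity is
\[
\ddiv(\pi^*f)\cdot G_1\cdots G_{p-1}=\varphi\,m^{p-1}\nu .
\]
For $s\in\{2,4,\dots,2^J\}$, consider the parameter ideal
\[
\fq_s=\bigl(f^m,\ g_1^{\varphi s^p},\ \dots,\ g_{p-1}^{\varphi s^p}\bigr),
\qquad e(\fq_s)=(m\varphi s^{p-1})^p\,\nu .
\]
Let $\Sigma$ be the set of all Rees valuations of these ideals. By
\eqref{eq:val}, every divisorial valuation $v$ centred at $\eta$ satisfies
\begin{equation}\label{eq:q}
v(\fq_s)\leq m\varphi s^{p-1}\,\nu^{1/p}\vol(v)^{-1/p}.
\end{equation}

\subsection*{Step 3. Proof of Item~\ref{il:ch1}}

Let $v=\ord_F$ be a Rees valuation of $\fq_s$. The reduced closed fibre of the
blow-up of $\fq_s$ is $\bP^{p-1}$ over the residue field of $R$, and $F$
dominates it. So the $p$ given generators of $\fq_s$ have the same value under
$v$. Moreover, dividing $p-1$ of them by the remaining one gives functions whose
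restrictions to $F$ are algebraically independent over the residue field.

Let $\zeta\in E$ be the centre of $v$ on $Y$. We have
\[
v(f)=\tfrac1m\,\varphi s^p\,v(g_1)\geq\varphi s^p\,v(E)>\varphi\,v(E),
\]
so $\zeta\in\Lambda_Y$. One of the $G_i$ therefore misses $\zeta$. All $v(g_i)$
are equal, so all $G_i$ miss $\zeta$.

Let $t_1,\dots,t_{n-p}\in R$ be units that lift a transcendence basis of the
residue field, and consider the rational $n$-form
\[
\omega=\dlog f\wedge\dlog g_1\wedge\dots\wedge\dlog g_{p-1}\wedge
\dlog t_1\wedge\dots\wedge\dlog t_{n-p}.
\]
Such a form has at most simple poles, and it has none where all the functions
are units. As $\Lambda_Y$ is integral, $\ddiv_Y(\omega)\geq-E-\Lambda_Y$ near
$\zeta$. All three divisors are $\bQ$-Cartier.

Up to a non-zero constant, $\omega$ is also the product of $\dlog g_1$ with the
logarithmic differentials of the $t_j$ and of the $p-1$ quotients of the other
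generators of $\fq_s$ by $g_1^{\varphi s^p}$. These $n-1$ functions restrict to
a transcendence basis of $\bC(F)$, and $v(g_1)>0$. So $\omega$ has a pole of
order exactly one along $F$. Therefore
\[
-1=v(\ddiv_Y\omega)+A_Y(v)-1\geq A_Y(v)-1-v(E)-v(\Lambda_Y).
\]
Using \eqref{eq:KY}, we deduce
\[
A(v)=A_Y(v)+(A(E)-1)\,v(E)\leq A(E)\,v(E)+v(\Lambda_Y)\leq v(\Lambda)
=\frac{\lambda}{m\varphi}\,v(\fq_s).
\]
By \eqref{eq:q} and \eqref{eq:E}, the right hand side is at most
$I_n\sigma_0s^{p-1}\vol(v)^{-1/p}\leq\sigma\vol(v)^{-1/p}$.

\subsection*{Step 4. Proof of Item~\ref{il:ch2}}

Let $k$ be a large integer and put
\[
\kappa=\frac{k}{3\gamma\nu^{1/p}},\qquad
i_s=\Bigl\lceil\frac{\kappa\,s^{1-p}}{\varphi}\Bigr\rceil,\qquad
\fc_\beta=\fa_\beta(\ord_E).
\]
Let $s\in\{2,\dots,2^J\}$. By assumption and \eqref{eq:q}, every Rees valuation
$v$ of $\fq_s$ satisfies $v(\fa^k)\geq\ell\,v(\fq_s)$, where
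$\ell=\lfloor3\kappa/(m\varphi s^{p-1})\rfloor$. Thus $\fa^k$ lies in the
integral closure of $\fq_s^\ell$. The normalisation of the Rees algebra is
finite, so this closure lies in $\fq_s^{\ell-\ell_0}$ for some $\ell_0$
independent of $k$.

In a product of $\ell-\ell_0$ generators of $\fq_s$, either at least half of the
factors equal $f^m$, or at least half are of the form $g_i^{\varphi s^p}$. For
large $k$, it follows that
\begin{equation}\label{eq:incl}
\fa^k\subseteq(f^{i_s})+\fc_{\kappa s}.
\end{equation}

The ideals $\fa^k+(f^{i_s})$, for $s=2,4,\dots,2^{J+1}$, form an increasing
chain. By \eqref{eq:incl}, each of its $J$ successive quotients admits a
surjection
\[
\frac{\fa^k+(f^{i_{2s}})}{\fa^k+(f^{i_s})}\ \twoheadrightarrow\
\frac{\fc_{\kappa s}+(f^{i_{2s}})}{\fc_{\kappa s}+(f^{i_s})}.
\]
Put $h(\beta)=\len R/\fc_\beta$. Since $(\fc_\beta:f^i)=\fc_{\beta-i\varphi}$,
the module on the right has length
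\[
h(\kappa s-\varphi i_{2s})-h(\kappa s-\varphi i_s)
=\frac{\nu\kappa^p}{p!}\Bigl(\bigl(s-(2s)^{1-p}\bigr)^p-\bigl(s-s^{1-p}\bigr)^p+o(1)\Bigr).
\]
As $s\geq2$ and $p\geq2$, the difference of $p$-th powers is at least
\[
p\,(1-s^{-p})^{p-1}(1-2^{1-p})\geq\tfrac34 .
\]
Adding up the $J$ contributions gives
$\len R/\fa^k\geq\frac J2\cdot\frac{\nu\kappa^p}{p!}$ for large $k$. Since
$\nu\kappa^p=k^p/(3\gamma)^p$, this is the required bound for $e(\fa)$. \qed

\part{Boundedness of singularities}\label{part:III}

\section{Multiplicities of non-klt loci}\label{sec:nklt}

\subsection{A nef divisor attached to a pair}

The next proposition replaces the singularities of a divisor by an ideal that is
supported on the non-klt locus and to which B\'ezout's inequality applies.
Item~\ref{il:n4} is used only in Section~\ref{sec:count}.

\begin{prop}[Nef model of the non-klt locus]\label{prop:nef}
In Setting~\ref{set}, let $D$ be an effective $\bQ$-Cartier $\bQ$-divisor. Then
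there are a resolution $g\colon\widetilde X\to X$, an effective $\bQ$-divisor
$N$ on $\widetilde X$, an ideal sheaf $\fa\subseteq\sO_X$ and a number
$\gamma>0$ with the following properties.
\begin{enumerate}
\item\label{il:n1} The zero set of $\fa$ is $\Nklt(X,D)$, and
$\gamma\,v(\fa)>v(D)-A(v)$ for all divisorial valuations $v$.
\item\label{il:n2} The divisor $M=g^*(K_X+D+2nH)-N$ is nef.
\item\label{il:n3} Over a neighbourhood of $x$, we have $N=\gamma\ddiv(\fa)$.
\item\label{il:n4} Suppose that an ideal sheaf $\fb$ and a rational number
$\beta>0$ are given, with $v(D)-\beta\,v(\fb)<A(v)$ for all divisorial $v$. Then
one can arrange that $\fb$ becomes invertible on $\widetilde X$ and that
\[
M^n\geq\vol\bigl(g^*(K_X+D+2nH)-\beta\ddiv(\fb)\bigr).
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: The ideal.} Let $\rho\colon X'\to X$ be a log resolution of
$(X,D)$, and of $\fb$ if it is given. Write $K_{X'}+\Gamma=\rho^*(K_X+D)$.
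Choose a rational number $b\in(0,1)$ that exceeds all those coefficients of
$\Gamma$ that are less than one. In the situation of \ref{il:n4}, let $b$ also
exceed all coefficients of $\Gamma-\beta\ddiv(\fb)$. Define $B'$ by replacing
each coefficient $a$ of $\Gamma$ with $\min\{a_+,b\}$. Then $(X',B')$ is klt,
the positive part of $\Gamma-B'$ lies over $\Nklt(X,D)$, and its negative part
is exceptional.

By \cite{BCHM10}, a $(K_{X'}+B')$-MMP over $X$ ends with a $\bQ$-factorial klt
pair $(Y,B)$ and a morphism $\pi\colon Y\to X$ such that $K_Y+B$ is
$\pi$-semiample. The divisor
\[
N_Y:=\pi^*(K_X+D)-(K_Y+B)
\]
is the push-forward of $\Gamma-B'$. It is effective by the negativity lemma, so
it lies over $\Nklt(X,D)$. For sufficiently divisible $\ell$, put
$\fa=\pi_*\sO_Y(-\ell N_Y)$ and $\gamma=1/\ell$. Then $N_Y=\gamma\ddiv(\fa)$.
The log discrepancy of a valuation $v$ for $(Y,B)$ equals
$A(v)-v(D)+\gamma\,v(\fa)$, and it is positive. This proves \ref{il:n1}.

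\smallskip
\emph{Step 2: A second MMP.} The divisor $H_Y=\pi^*H$ is semiample and big, and
$K_Y+B+\lambda H_Y$ is nef for large $\lambda$. Run a $(K_Y+B+2nH_Y)$-MMP with
scaling of $H_Y$. It terminates by \cite[Cor.~1.4.2]{BCHM10}. Denote its models
by $Y_i$ and the strict transforms by $B_i$ and $H_i$. The ray contracted on
$Y_i$ is $H_i$-positive, and it is $(K_{Y_i}+B_i+\lambda_iH_i)$-trivial for some
$\lambda_i>2n$. In particular, it is $(K_{Y_i}+B_i)$-negative.

We claim that no step affects $\pi^{-1}(x)$. Assume inductively that
$Y\dashrightarrow Y_i$ is an isomorphism on a neighbourhood $U$ of
$\pi^{-1}(x)$. Suppose that a positive-dimensional fibre of the next contraction
meets $\pi^{-1}(x)$. By Fact~\ref{fact:length}, there is a contracted rational
curve $C\subset Y_i$ that meets $\pi^{-1}(x)$ and satisfies
\[
H_i\cdot C\leq2n/\lambda_i<1 .
\]
Let $C_Y$ be its strict transform on $Y$. All earlier steps were positive for
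the transforms of $H_Y$. On a common resolution, the pull-back of $H_i$ is
therefore the pull-back of $H_Y$ plus an effective divisor that vanishes over
$U$. As $C$ meets $U$, we get $H_Y\cdot C_Y\leq H_i\cdot C<1$.

Since $x$ is thick, $\pi(C_Y)$ cannot be a curve. So
$C_Y\subseteq\pi^{-1}(x)\subset U$, and
\[
(K_{Y_i}+B_i)\cdot C=(K_Y+B)\cdot C_Y\geq0 .
\]
This is a contradiction, and the claim follows. In particular, the MMP does not
end with a Mori fibre space.

\smallskip
\emph{Step 3: End of proof.} Let $\widetilde X$ be a common resolution of $X'$,
$Y$ and the final model $Y_i$. Let $M$ be the pull-back of the nef divisor
$K_{Y_i}+B_i+2nH_i$. The pull-back of $K_Y+B+2nH_Y$ is $M+F$, where $F$ is
effective and vanishes over a neighbourhood of $x$. Let $N$ be the sum of $F$
and the pull-back of $N_Y$. Then \ref{il:n2} and \ref{il:n3} hold.

Both programs preserve volumes, so $M^n=\vol(K_{X'}+B'+2n\rho^*H)$. In the
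situation of \ref{il:n4}, our choice of $b$ gives
$\Gamma-B'\leq\beta\ddiv(\fb)$. Item~\ref{il:n4} follows.
\end{proof}

\begin{obs}[Removing a component]\label{obs:remove}
In Proposition~\ref{prop:nef}, let $\eta$ be the generic point of a component of
$\Nklt(X,D)$, of codimension $p$. Suppose that
$\gamma^pe(\fa_\eta)\leq a^p\,\hvol(\eta,X)$. By \eqref{eq:val}, we then have
$\gamma\,v(\fa)\leq a\,A(v)$ for all $v$ centred at $\eta$. Hence
$v(D)<(1+a)A(v)$ for these valuations, and $(X,\frac1{1+a}D)$ is klt at $\eta$.
\end{obs}

\subsection{Consequences}

For the rest of this section and the next, set
\[
C_0=(2n+2)^n\,V/\vartheta_n .
\]

\begin{cor}[Upper bound for multiplicities]\label{cor:upper}
In Proposition~\ref{prop:nef}, assume that $H-D$ is nef. Let $\eta$ be the
generic point of a component $Z\ni x$ of $\Nklt(X,D)$, of codimension $p$. Then
$\gamma^pe(\fa_\eta)\leq C_0$.
\end{cor}

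\begin{proof}
As $2H-K_X-D$ is nef, so is $(2n+2)g^*H-N$. Apply Lemma~\ref{lem:bezout} with
$L=(2n+2)H$, and use Lemma~\ref{lem:degree}.
\end{proof}

\begin{cor}[Local volumes bound thresholds]\label{cor:lct}
Given $n$, $V$ and $\delta>0$, there is a rational number
$c=c(n,V,\delta)\in(0,1]$ such that the following holds in Setting~\ref{set}.
Let $1\leq q\leq n$, and assume that $\hvol(\eta,X)\geq\delta$ for all
generisations $\eta$ of $x$ of codimension between $1$ and $q$. If $D$ is an
effective $\bQ$-Cartier $\bQ$-divisor with $H-D$ nef, then $(X,cD)$ is klt at
all these points.
\end{cor}

\begin{proof}
Choose an integer $a\geq\max\{1,C_0/\delta\}$ and put $D_p=(1+a)^{-p}D$. We show
by induction on $p\leq q$ that $(X,D_p)$ is klt at all generisations of $x$ of
codimension at most $p$. This is clear for $p=0$.

Let $\eta$ be a generisation of codimension $p$ at which $(X,D_{p-1})$ is not
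klt. By induction, $\eta$ is the generic point of a component of
$\Nklt(X,D_{p-1})$. Corollary~\ref{cor:upper} and Observation~\ref{obs:remove},
applied to $D_{p-1}$, show that $(X,D_p)$ is klt at $\eta$. We may thus take
$c=(1+a)^{-n}$.
\end{proof}

\begin{cor}[Seshadri constants at very general points]\label{cor:gensesh}
In Setting~\ref{set}, there is a positive integer $a=a(n,V)$ such that
$\varepsilon(aH,y)>n+1$ for very general $y\in X$.
\end{cor}

\begin{proof}
The point $y$ is smooth, and it is thick by Lemma~\ref{lem:general}. By
Reminder~\ref{rem:val}, Corollary~\ref{cor:lct} applies at $y$ with $\delta=1$
and $q=n$. Hence $\ord_yD<n/c(n,V,1)$ for all effective $D\sim_\bQ H$. Since
$H^n\geq\vartheta_n$, Fact~\ref{fact:AI} bounds $\varepsilon(H,y)$ from below.
\end{proof}

\section{Bounding local volumes}

\subsection{Main result}

\begin{thm}[Boundedness of local volumes]\label{thm:main}
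Given $n$ and $V$, there is a number $\delta>0$ such that the following holds in
Setting~\ref{set}. We have $\hvol(x,X)\geq\delta$, and $\lct_x(X;D)\geq\delta$
for every effective $\bQ$-Cartier $\bQ$-divisor $D$ with $H-D$ nef.
\end{thm}

\begin{proof}
We construct numbers $1=\delta_1\geq\delta_2\geq\dots\geq\delta_n>0$, depending
only on $n$ and $V$, such that $\hvol(\eta,X)\geq\delta_p$ for every
generisation $\eta$ of $x$ of codimension $p$. The first assertion is the case
$p=n$, and the second then follows from Corollary~\ref{cor:lct}. The case $p=1$
holds because $X$ is normal. Let $p\geq2$ and assume that $\delta_{p-1}$ has
been found.

\smallskip
\emph{Step 1: Choice of constants.} Take $c=c(n,V,\delta_{p-1})$ from
Corollary~\ref{cor:lct} and $a$ from Corollary~\ref{cor:gensesh}. Put
$\tau=c/(a+1)$ and $\sigma=\tau/4$. Fix an integer $J>2\,(6/\tau)^pC_0$, and set
\[
\delta_p=\min\Bigl\{\delta_{p-1},\
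\Bigl(\frac{\sigma}{I_n\,2^{J(p-1)}}\Bigr)^p\Bigr\}.
\]
Suppose that some generisation $\eta$ of $x$, of codimension $p$, has
$\hvol(\eta,X)<\delta_p$. Let $\Sigma$ be the set of valuations given by
Proposition~\ref{prop:chain}.

\smallskip
\emph{Step 2: A non-klt centre at $\eta$.} By Theorem~\ref{thm:D}, and because
$p\geq2$, there is an effective divisor $W\sim_\bQ K_X+aH$ with
\[
v(W)\geq\vol(v)^{-1/p}-A(v)\qquad\text{for all }v\in\Sigma .
\]
Put $D=\tau W$. The divisor $H-\frac1{a+1}W$ is nef, and so is $H-D$. By
Corollary~\ref{cor:lct} with $q=p-1$, the pair $(X,D)$ is klt at all
generisations of $x$ of codimension less than $p$. On the other hand,
Proposition~\ref{prop:chain}\ref{il:ch1} gives
\begin{equation}\label{eq:gain}
v(D)-A(v)\geq\tau\vol(v)^{-1/p}-2A(v)\geq\tfrac\tau2\vol(v)^{-1/p}>0
\end{equation}
for all $v\in\Sigma$. So $\eta$ is the generic point of a component of
$\Nklt(X,D)$.

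\smallskip
\emph{Step 3: Comparison of multiplicities.} Take $\fa$ and $\gamma$ from
Proposition~\ref{prop:nef}. By \eqref{eq:gain}, we have
$\frac{2\gamma}\tau\,v(\fa)\geq\vol(v)^{-1/p}$ for all $v\in\Sigma$.
Proposition~\ref{prop:chain}\ref{il:ch2} and Corollary~\ref{cor:upper} now give
\[
\frac J{2\cdot3^p}\leq\Bigl(\frac2\tau\Bigr)^p\gamma^pe(\fa_\eta)
\leq\Bigl(\frac2\tau\Bigr)^pC_0 .
\]
This contradicts the choice of $J$.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:A} and Corollary~\ref*{cor:B}}\label{ssec:AB}

Theorem~\ref{thm:A} is invariant under rescaling $H$, and we may assume
$\theta\leq1$. Rescale $H$ so that $\theta^{-n}\leq H^n\leq2\theta^{-n}$. Then
$x$ is thick, $H-K_X$ is nef, and $H^n\geq1$. Theorem~\ref{thm:A} follows from
Theorem~\ref{thm:main} with $V=2\theta^{-n}$.

The first assertion of Corollary~\ref{cor:B} follows from
Fact~\ref{fact:local}\ref{il:pi} and~\ref{il:mult}. A quasi-\'etale cover is
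\'etale over $X_{\reg}$, so the stabilisers over $x$ in a Galois cover are
quotients of $\pi_1^{\mathrm{loc}}(x)$. Finally, if every subvariety $Z\ni x$
with $0<\dim Z<n$ is of general type, then $\theta(x,H)=1$ for every $H$. \qed

\section{Counting singularities}\label{sec:count}

\subsection{Seshadri constants at smooth points}

The last assertion of Theorem~\ref{thm:C} needs a bound for Seshadri constants
at all smooth points.

\begin{prop}[Seshadri constants and degrees]\label{prop:sesh}
Let $X$ be a projective klt variety of dimension $n\geq2$ with $K_X\equiv0$, let
$H$ be an ample $\bQ$-divisor, and let $y$ be a smooth point. Assume that
$H^{\dim Z}\cdot Z\geq1$ for all positive-dimensional subvarieties $Z\ni y$.
Then $\varepsilon(H,y)$ has a positive lower bound that depends only on $n$.
\end{prop}

\begin{proof}
The point $y$ is thick. Put $b_0=2^nn$ and $t=\frac12(b_0+2n)^{-n}$. Vanishing
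to order $t$ at $y$ lowers the volume of $H$ by at most $t^n$. By Fujita
approximation, \cite[Thm.~11.4.11]{Laz04}, there is a divisible $\ell$ such that
the base ideal $\fb$ of $H^0(X,\sO_X(\ell H)\otimes\fm_y^{\ell t})$ satisfies
\[
\bigl(H-\tfrac1\ell\ddiv(\fb)\bigr)^n\geq H^n-2t^n
\]
on a log resolution. Let $D\sim_\bQ H$ be $1/\ell$ times the average of many
general members of this linear system. For rational $b\in[1,b_0]$, put
$D_b=\frac btD$. Then $\ord_yD_b\geq b$. By Bertini's theorem,
$v(D_b)-\frac b{t\ell}v(\fb)<A(v)$ for all divisorial $v$.

Apply Proposition~\ref{prop:nef} to $D_b$ at the point $y$, and write
$L=(\frac bt+2n)H$. Item~\ref{il:n4} gives
$M^n\geq(\frac bt+2n)^n(H^n-2t^n)$, and therefore
\[
L^n-M^n\leq2(b+2nt)^n\leq1/t .
\]
Let $Z\ni y$ be a positive-dimensional component of $\Nklt(X,D_b)$, with generic
point $\eta$ and codimension $p$. We have $L^{\dim Z}\cdot Z\geq1/t$, so
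Lemma~\ref{lem:bezout} yields $\gamma^pe(\fa_\eta)\leq1\leq\hvol(\eta,X)$. By
Observation~\ref{obs:remove}, the pair $(X,D_{b/2})$ is klt at $\eta$.

Start with $b=b_0$ and halve $b$ once for each codimension $p=1,\dots,n-1$. It
follows that $(X,D_{2n})$ is klt on a punctured neighbourhood of $y$. For
$b=2n$, the point $y$ is thus isolated in $g(\supp N)$, and
$\gamma\ord_y(\fa)>n$. Let $C\ni y$ be a curve. Intersecting the nef divisor $M$
with a curve that dominates $C$, we obtain
$(\frac{2n}t+2n)\,H\cdot C\geq n\mult_yC$.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:C}}

The number $\varepsilon$ is positive by Seshadri's criterion. Let $L=aH$ for a
rational number $a>(n+1)/\varepsilon$. For each $j$ choose a divisorial
valuation $v_j$ centred at $\eta_j$, and let $\epsilon>0$. Apply
Theorem~\ref{thm:D} to $\Sigma=\{v_j\}$ at every smooth point. Finitely many of
the resulting divisors have no common point in $X_{\reg}$. For a suitable
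$\ell$, their multiples are cut out by sections of $\sO_X(\ell(K_X+L))$. These
sections define an ideal $\fb$ whose zero set lies in the singular locus, and
\[
\tfrac1\ell\,v_j(\fb)\geq p_j\vol(v_j)^{-1/p_j}-A(v_j)-\epsilon .
\]
Whenever the right hand side is positive, $Z_j$ is a component of the zero set
of $\fb$, and \eqref{eq:val} gives
\[
\ell^{-p_j}e(\fb_{\eta_j})\geq
\bigl(p_j-(A(v_j)+\epsilon)\vol(v_j)^{1/p_j}\bigr)^{p_j}.
\]
On a log resolution of $\fb$, the divisor $L-\frac1\ell\ddiv(\fb)$ is nef. Apply
Lemma~\ref{lem:bezout}, let $\epsilon\to0$, and take the supremum over the
$v_j$. This gives
\[
\sum_j\bigl(p_j-\hvol(\eta_j,X)^{1/p_j}\bigr)_+^{p_j}\,L^{n-p_j}\cdot Z_j\leq L^n .
\]
Letting $a\to(n+1)/\varepsilon$ proves \eqref{eq:C}. Inequality~\eqref{eq:C2}
follows from Fact~\ref{fact:local}\ref{il:pi}.

For the last assertion, rescale $H$ so that
$\theta^{-n}\leq H^n\leq2\theta^{-n}$. Proposition~\ref{prop:sesh} bounds
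$\varepsilon$ from below. By Fact~\ref{fact:local}\ref{il:gap}, every isolated
singular point then contributes to \eqref{eq:C} at least a positive constant
that depends only on $n$. \qed

\section{Examples}

The first example shows that the assumptions of Theorems~\ref{thm:A}
and~\ref{thm:C} hold for unbounded collections of varieties.

\begin{example}[Unbounded degree]\label{ex:kummer}
Let $A$ be a very general Abelian surface with a polarisation of type $(1,d)$,
and let $X=A/\{\pm1\}$. The Picard number of $X$ is one, and every curve
$C\subset X$ has $C^2\geq d$. For any ample $H$, we get
$H\cdot C=\sqrt{C^2}\sqrt{H^2}\geq\sqrt{H^2}$. So $\theta(x,H)=1$ at every
point, while the least volume of an ample Weil divisor on $X$ tends to infinity
with $d$.
\end{example}

The second example shows that thickness cannot be omitted from
Theorem~\ref{thm:main}.

\begin{example}[Markov planes]\label{ex:markov}
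Let $a\leq b\leq c$ be positive integers with $a^2+b^2+c^2=3abc$. Let
$X=\bP(a^2,b^2,c^2)$ and $H=-K_X$. Then $H-K_X$ is ample and $H^2=9$. The point
$x=[0:0:1]$ has normalised volume $4/c^2$, which can be arbitrarily small. It
lies on the rational curve $\{x_0=0\}$, whose degree is $3a/(bc)\leq3/c$.
\end{example}

\end{document}
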